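# Hyperkähler fourfolds have second Betti number at least five

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every compact irreducible hyperkähler fourfold has topological Euler characteristic at least 108. The bound is attained by the generalized Kummer fourfold. In particular, there are no hyperkähler fourfolds with $b_2=3$ or $b_2=4$. Combined with the recent finiteness theorem for $b_2\ge5$, this shows that hyperkähler fourfolds form finitely many deformation classes.

## 1. Introduction

A *hyperkähler fourfold* is a simply connected compact Kähler manifold $X$ of complex dimension four such that $H^0(X,\Omega_X^2)$ is spanned by a symplectic form. Two deformation classes are known [Bea]:

- Hilbert squares of K3 surfaces, with $(b_2,b_3,\chi)=(23,0,324)$;
- generalized Kummer fourfolds, with $(b_2,b_3,\chi)=(7,8,108)$.

This scarcity is one of Menet's motivations for extending the global Torelli theorem to orbifolds [Me]. Whether there are other smooth examples is a basic question of the subject.

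Much of the theory, for instance the Torelli theorem of Bakker and Lehn [BL], assumes $b_2\ge5$. This assumption guarantees an isotropic class in $H^2(X,\mathbb Z)$, and hence access to Lagrangian fibrations. A priori one only has $b_2\geq3$, and primitively symplectic orbifolds of dimension four with $b_2=3$ do exist [FM].

**Previous results.**

- Guan [Gu] proved that $b_2=23$ or $b_2\le8$, and reduced $(b_2,b_3)$ to a finite list. The list contains $(3,4l)$ for $0\le l\le17$ and $(4,4l)$ for $0\le l\le15$.
- Beckmann and Song [BS] obtained $b_2\in\{5,6,7,23\}$, assuming a conjecture on generalized Fujiki constants.
- In each dimension there are finitely many deformation classes with $b_2\ge5$. This follows from the boundedness theorem of Engel, Filipazzi, Greer, Mauri and Svaldi [EFGMS] and the recent proofs of the SYZ conjecture [OAI, EM].
- Building on [DHMV], Fu, Wang and Zheng [FWZ] proved that fourfolds with $b_2=23$ are of $K3^{[2]}$ type. They report a preprint, cited there as [Baj26], claiming that every fourfold with $b_2\ge5$ is of one of the two known types.

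These results leave open the cases $b_2=3$ and $b_2=4$. We show that neither occurs.

**Theorem 1.** *Every hyperkähler fourfold satisfies $\chi(X)\ge108$, or equivalently*
$$4b_2(X)-b_3(X)\ge20 .$$
*In particular $b_2(X)\ge5$.*

**Corollary 2.**

1. *The pair $(b_2,b_3)$ of a hyperkähler fourfold is one of $(5,0)$, $(6,0)$, $(6,4)$, $(7,0)$, $(7,8)$, $(8,0)$, $(23,0)$.*
2. *Every hyperkähler fourfold deforms to one with a Lagrangian fibration, and there are only finitely many deformation classes of hyperkähler fourfolds.*
3. *If the classification announced for $b_2\geq 5$ holds, then every hyperkähler fourfold is of $K3^{[2]}$ type or of generalized Kummer type.*

Part 1 follows from Theorem 1 and Guan's list. Part 2 follows from Theorem 1 and [EM, Corollary 1.2 and its proof]. I have not checked the announced classification, and it is used only in part 3. The proof of Theorem 1 does not use the SYZ conjecture.

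**Method.** Take $X$ very general, with a Kähler class $h$, and let $\zeta$ be the tautological class on $\mathbb P(T_X)$. Blowing up the diagonal of $X\times X$ gives a lower bound for $\int\operatorname{vol}(h+t\zeta)\,dt$. When $\chi<108$ we prove an incompatible upper bound.

The volume can differ from $(h+t\zeta)^7$ only because of surfaces in $X$. We control these surfaces by two curvature identities (§3). We then control their total effect on the volume by a differential inequality (§§5–6), which needs no bound on their number.

The study of $\mathbb P(T_X)$ for very general $X$ through the Demailly–Păun criterion is due to Anella and Höring [AH], and was applied to Betti numbers of sixfolds in [FWWZ]. The curvature computations use ideas of Kapranov [Ka] and Hitchin–Sawon [HS]. The parity property (P) below is of the same kind as [Me, Lemma 4.4].

## 2. Preliminaries

### 2.1 Numerical invariants

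Salamon's relation gives $\chi=c_4=48+12b_2-3b_3$, and $4$ divides $b_3$ [Sa]. Thus
$$n:=252-\chi/12=248-b_2+b_3/4$$
is an integer. Guan's bound $b_3\le68$ gives $n\le262$. Theorem 1 says that $n\le243$. **We assume from now on that $244\le n\le262$**, and derive a contradiction.

Riemann–Roch gives $3c_2^2-c_4=2160$. Hence
$$c_2^2-c_4=8n-1296,\qquad \int_X\sqrt{\operatorname{td}_X}=\frac{7c_2^2-4c_4}{5760}=\frac n{288}.$$
For a Kähler class $h$ one has $c_2h^2>0$ and $(c_2h^2)^2=384\,h^4\int_X\sqrt{\operatorname{td}_X}$ by [HS]. We may therefore scale $h$ so that
$$h^4=\frac{12n}{25},\qquad c_2h^2=\frac{4n}5. \tag{2.1}$$

Let $\pi:E=\mathbb P(T_X)\to X$ be the bundle of lines and let $\zeta=c_1(\mathcal O_E(1))$. We omit pullbacks from the notation. Put $\ell_t=h+t\zeta$. Since $\pi_*\zeta^3=1$, $\pi_*\zeta^5=-c_2$ and $\pi_*\zeta^7=c_2^2-c_4$, while even powers of $\zeta$ push forward to zero,
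$$p(t):=\ell_t^7=\frac{84n}5(t^3-t^5)+(8n-1296)t^7, \tag{2.2}$$
$$h\ell_t^6=p(t)-\frac t7p'(t)=\frac{24n}5(2t^3-t^5). \tag{2.3}$$

### 2.2 Very general fourfolds

After a small deformation, every rational Hodge class on $X$ remains a Hodge class on all small deformations. We fix such an $X$, and a Kähler class $h$ satisfying (2.1). We give $X$ the hyperkähler metric with $[\omega_I]=h$, and put $\sigma=\omega_J+i\omega_K$.

By local Torelli, $H^2(X,\mathbb Q)$ has no nonzero Hodge classes. Neither does $H^6(X,\mathbb Q)$, by Poincaré duality and the Beauville–Bogomolov form. So $X$ contains no curves and no divisors. Pushing forward to $X$ also gives the following.

**(P)** *Let $M\to X$ be a holomorphic map from a compact Kähler manifold of dimension $r$. Let $D_1,\dots,D_{r-j}$ be real combinations of first Chern classes of line bundles on $M$. If $j$ is odd, then $h^jD_1\cdots D_{r-j}=0$.*

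The class of an irreducible surface in $X$ stays of type $(2,2)$ along the twistor family, so it is $SU(2)$-invariant. By Verbitsky [V1, V2], the surface is trianalytic, its normalization $Z$ is smooth, and $f:Z\to X$ is a totally geodesic immersion whose tangent spaces are quaternionic lines. In particular $Z$ is a K3 surface or a torus. It contains no curves, since $X$ contains none.

### 2.3 Positivity

We use the following results on a compact Kähler manifold $M$ of dimension $r$.

**(A)** [DP] A nef class $\alpha$ is Kähler if $\alpha^{\dim V}\cdot V>0$ for every irreducible subvariety $V$. Consequently, a path of classes that starts at a Kähler class, and along which these numbers stay positive, consists of Kähler classes.

**(B)** [Bo] The volume is a continuous function on $H^{1,1}(M,\mathbb R)$. It is positive exactly on big classes, and equals $\alpha^r$ on nef classes. It is invariant under modifications and does not decrease when a pseudoeffective class is added.

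If $\alpha$ is big, $\operatorname{vol}(\alpha)$ is the supremum of $P^r$ over all decompositions $\mu^*\alpha=P+G$, where $\mu$ is a modification with smooth source, $P$ is Kähler and $G$ is an effective $\mathbb R$-divisor. By the Khovanskii–Teissier inequalities, $\operatorname{vol}^{1/r}$ is therefore concave on the big cone.

The volume is upper semicontinuous in smooth families of compact Kähler manifolds (Proposition 4.17 in the arXiv version of [Bo]).

**(C)** [To, Theorem 1.1] If $\alpha,\beta$ are nef, then $\operatorname{vol}(\alpha-\beta)\ge\alpha^r-r\alpha^{r-1}\beta$.

A class is called pseudoeffective on a subvariety if it is so on a resolution of that subvariety.

## 3. Two identities for surfaces

Let $f:Z\to X$ be as in §2.2. There is a parallel splitting $f^*T_X=T\oplus N$, with $T=T_Z$, which is orthogonal for both the metric and $\sigma$. Both summands are $SU(2)$-bundles with anti-self-dual curvature. Put
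$$d=\int_Zh^2,\qquad e=c_2(T)\in\{0,24\},\qquad k=c_2(N).$$

We call $T$ or $N$ *split* if it becomes a parallel sum $L\oplus L^{-1}$ on a finite étale cover of $Z$. If it is not split, the closure of its holonomy group is $SU(2)$.

**Proposition 3.1.** *We have $k\ge0$. There are real numbers $\rho\ge0$ and $\delta$, with $\delta=0$ or $\delta\ge2$, such that*
$$\frac{3(c_2h^2)\,d}{h^4}=e+3k+\rho, \tag{3.1}$$
$$\frac{3d^2}{h^4}=\frac k3+\frac\rho{12}+\delta. \tag{3.2}$$
*If $N$ is split, then $\rho\ge2k$.*

*Proof.* Each identity comes from restricting a class in $H^2(X,\mathcal O_X)=\mathbb C\bar\sigma$ to $Z$. The quaternionic symmetry gives
$$\int_X\sigma^2\bar\sigma^2=\frac83h^4,\qquad \int_Xc_2\,\sigma\bar\sigma=2c_2h^2,\qquad\int_Z\sigma\bar\sigma=2d. \tag{3.3}$$

**Step 1: the first identity.** Lowering an index with $\sigma$, view the curvature of $X$ as a $\bar\partial$-closed $(0,1)$-form $R=(R_{\alpha\beta\gamma})$ with values in $S^3\Omega_X^1$, as in [Ka].

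Let $\Lambda$ be contraction with $\sigma^{-1}$, normalized by $\Lambda\sigma=2$. For the Chern form $c_2$ we have $c_2\wedge\sigma=\frac12\sigma^2\wedge\Lambda c_2$, and
$$\Lambda c_2=C\sum\sigma^{\alpha\alpha'}\sigma^{\beta\beta'}\sigma^{\gamma\gamma'}R_{\alpha\beta\gamma}\wedge R_{\alpha'\beta'\gamma'} \tag{3.4}$$
with a universal constant $C$. The class of $\Lambda c_2$ is a multiple of $\bar\sigma$. By (3.3) the multiple is $3c_2h^2/(2h^4)$. Hence $\int_Z\sigma\wedge\Lambda c_2$ is the left side of (3.1).

Now pull $R$ back to $Z$, and use unitary symplectic frames of $T$ and $N$. Since the splitting is parallel, the components of type $TTN$ vanish. After wedging (3.4) with $\sigma$:

- the terms of type $TTT$ give the Chern form $c_2(T)$;
- each of the three arrangements of type $TNN$ gives the Chern form $c_2(N)$.

Define $\rho$ to be the integral of the terms of type $NNN$. This proves (3.1).

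Use $J$ to regard the form index of $R$ as a fourth holomorphic index. The resulting tensor is real for the quaternionic structure: raising its four indices with $\sigma$ gives its complex conjugate. So for each fixed $(\alpha,\beta,\gamma)$, the corresponding term of $\sigma\wedge f^*\Lambda c_2$ equals $|f^*R_{\alpha\beta\gamma}|^2\,d\mathrm{vol}_Z$ times one universal constant. This constant is positive, because $c_2>0$ for a K3 surface. Thus $k\geq0$ and $\rho\ge0$.

**Step 2: the split case.** Pass to a cover on which $N=L\oplus L^{-1}$; this multiplies $k$ and $\rho$ by the same factor. Use indices $+,-$ for these two summands, with $\sigma^{+-}=1$, and indices $i,j$ for $T$. The curvature of $N$ is diagonal, so $R_{i++}=R_{i--}=0$.

By (3.4), we have $\rho=\rho'+\rho''$, where
$$\rho'=2C\int_Z\sigma\wedge R_{+++}\wedge R_{---},\qquad \rho''=-6C\int_Z\sigma\wedge R_{++-}\wedge R_{+--},$$
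and
$$k=-2C\int_Z\sigma\wedge\sum\sigma^{ij}R_{i+-}\wedge R_{j+-}.$$
Step 1 shows that $\rho''\ge0$.

The symmetrization in $\alpha,\beta,\gamma,\lambda$ of $\sum\sigma^{\epsilon\epsilon'}R_{\alpha\beta\epsilon}\wedge R_{\gamma\lambda\epsilon'}$ is a multiple of $\bar\partial(\nabla^{1,0}R)$, so it is $\bar\partial$-exact. This is the Jacobi identity of [Ka]. Its $(+,+,-,-)$ component takes values in a trivial holomorphic summand, and is proportional to
$$R_{+++}\wedge R_{---}+3R_{++-}\wedge R_{+--}+2\sum\sigma^{ij}R_{i+-}\wedge R_{j+-}.$$
Integrating against $\sigma$ gives $\rho'-\rho''-2k=0$. Hence $\rho=2k+2\rho''\ge2k$.

**Step 3: the current of $Z$.** Define a $\bar\partial$-closed $(0,2)$-current $\Phi$ on $X$ by
$$\langle\Phi,\sigma^2\wedge\psi\rangle=\int_Zf^*(\sigma\wedge\psi),\qquad\psi\in A^{0,2}(X).$$
By (3.3), $[\Phi]=\frac{3d}{4h^4}\bar\sigma$. So the left side of (3.2) is $2\int_Z\sigma\wedge f^*[\Phi]$. We now compute this number near $Z$.

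Let $r:U\to Z$ be a thin disc bundle in $N$. The metric is real analytic, so Kähler normal coordinates define a smooth map $\exp:U\to X$ that is holomorphic on each fibre (compare [Ka]). In a holomorphic chart of $X$ with Christoffel symbols $\Gamma$,
$$\exp(z,y)=f(z)+y-\tfrac12\Gamma_{f(z)}(y,y)+O(|y|^3). \tag{3.5}$$
This map is a local diffeomorphism. Give $U$ the pulled-back complex structure. The projection $r$ need not be holomorphic.

Distinct branches of $f(Z)$ through a point are totally geodesic, so their tangent spaces are distinct quaternionic lines. They are therefore transversal. Hence
$$\exp^*\Phi=\Phi_0+\sum\Phi_{z,z'}.$$
Here $\Phi_0$ is supported on the zero section. The finite sum runs over ordered pairs $z\ne z'$ with $f(z)=f(z')$, and $\Phi_{z,z'}$ is supported on a copy of the branch through $z'$, meeting the zero section at $z$.

For such a pair, choose holomorphic coordinates $(x^1,x^2,s^1,s^2)$ in which that branch is $\{s=0\}$ and $\sigma=dx^1\wedge dx^2+ds^1\wedge ds^2$ at the origin. Locally, $\Phi_{z,z'}$ is $\bar\partial$ of the normalized Bochner–Martinelli $(0,1)$-form in $s$, multiplied by a holomorphic function with value $\frac12$ at the origin. Cutting off this primitive and applying the Bochner–Martinelli formula on $Z$ gives
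$$2\int_Z\sigma\wedge[\Phi_{z,z'}]|_Z=\frac{\sigma}{ds^1\wedge ds^2}\bigg|_{T_zZ}.$$
The plane $T_zZ$ is the graph $x=Qs$ of a quaternion-linear map. So the right side equals $1+\det Q$, and $\det Q\geq0$.

Let $\delta$ be the sum of these contributions. Since the pairs are ordered, $\delta=0$ or $\delta\ge2$.

**Step 4: the zero section.** We claim that there are universal constants $C_1,C_2$ such that
$$2\int_Z\sigma\wedge[\Phi_0]|_Z=C_1k+C_2\rho. \tag{3.6}$$
We find a smooth representative of $[\Phi_0]$ by a Dolbeault version of the Serre construction.

Take local holomorphic coordinates $z_1,z_2$ on $Z$. Take a holomorphic symplectic frame of $N$, with fibre coordinates $y^a$ and connection matrix $\sum\theta_idz_i$. The $(0,1)$-vectors on $U$ are those that annihilate the components of (3.5). They are spanned by the $\partial/\partial\bar y^a$ and by two fields
$$V_j=\frac\partial{\partial\bar z_j}+\sum_i\xi_j^i\Big(\frac\partial{\partial z_i}-\sum_a(\theta_iy)^a\frac\partial{\partial y^a}\Big)+\sum_av_j^a\frac\partial{\partial y^a},$$
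where $\xi_j$ and $v_j$ are holomorphic in $y$. Differentiating (3.5) gives, in $T\oplus N$,
$$(\xi_j,v_j)=\tfrac12R_j(y,y)+O(|y|^3),$$
where $R_j=\partial(\Gamma\circ f)/\partial\bar z_j$ is the curvature. The four fields commute, since their brackets are $(0,1)$-vectors with no $\partial/\partial\bar z$ or $\partial/\partial\bar y$ component.

Let $\nabla$ be the pulled-back connection on $r^*N$. The tautological section $y$ satisfies $\nabla_{V_j}y=v_j$. We can write $v_j=B_jy$, where $B_j$ is a trace-free endomorphism of $N$, holomorphic in $y$, and
$$B_j=\tfrac12R_j(y,\cdot)^N+O(|y|^2).$$

Indeed, the linear term is trace-free by the symmetry of $R$. Write the remainder of $v_j$ as $B'y$ with $B'=O(|y|^2)$, and write $\operatorname{tr}B'=\sigma(y,a)$ with $a=O(|y|)$. Then replace $B'$ by $B'-a\otimes\sigma(y,\cdot)$. Both $B'$ and $a$ are obtained canonically by integrating derivatives along rays, so $B=\sum B_jd\bar z_j$ is globally defined.

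The $(0,1)$-connection $D=\nabla^{0,1}-B$ preserves $\sigma|_N$ and satisfies $Dy=0$. Its curvature $D^2$ is trace-free and kills $y$. Its only component is the one on $(V_1,V_2)$, which is holomorphic in $y$. Hence
$$D^2=\gamma\cdot\big(y\otimes\sigma(y,\cdot)\big) \tag{3.7}$$
for a $(0,2)$-form $\gamma$. By Hartogs' theorem on the fibres, $\gamma$ is smooth on all of $U$.

On $U\setminus Z$, let $y'$ be the section orthogonal to $y$ with $\sigma(y,y')=1$. Then $Dy'=\beta\otimes y$ for a $(0,1)$-form $\beta$, and (3.7) gives $\bar\partial\beta=\gamma$. On each fibre, $\beta$ is a universal nonzero multiple of the Bochner–Martinelli form, while $\beta(V_j)=O(|y|^{-2})$. Applying Stokes' theorem outside the tubes $|y|=\varepsilon$ gives
$$\bar\partial\beta=\gamma-C_0\Phi_0$$
as currents on $U$, with $C_0\neq0$ universal. Thus $[\Phi_0]=[\gamma]/C_0$.

It remains to compute $\gamma|_Z$. A superscript $(m)$ denotes the part of degree $m$ in $y$, and $F^N$ denotes the curvature of $N$. The quadratic part of $D^2(V_1,V_2)$ is
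$$\begin{aligned}
&-\big(\partial_{\bar z_1}B_2^{(2)}-\partial_{\bar z_2}B_1^{(2)}\big)\\
&+F^N(\partial_{\bar z_1},\xi_2^{(2)})-F^N(\partial_{\bar z_2},\xi_1^{(2)})\\
&-v_1^{(2)}\cdot\partial_yB_2^{(1)}+v_2^{(2)}\cdot\partial_yB_1^{(1)}+[B_1^{(1)},B_2^{(1)}].
\end{aligned}$$
By (3.7), we obtain $\gamma|_Z$ by projecting this onto the trivial summand of $S^2N^*\otimes\mathfrak{sl}(N)$.

The first line contributes a $\bar\partial$-exact form. The second line contributes a universal bilinear expression in the $TNN$ components of $R_1$ and $R_2$. The third line contributes one in their $NNN$ components. Both expressions are invariant under $SL(T)\times SL(N)$.

The representations $T\otimes S^2N$ and $S^3N$ are irreducible, so each has a unique invariant bilinear form up to scale. The two expressions are therefore universal multiples of the corresponding terms of (3.4). This proves (3.6).

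**Step 5: the constants.** Steps 1, 3 and 4 apply to any compact hyperkähler surface in a compact fourfold with a hyperkähler metric, provided that $[\Lambda c_2]$ and $[\Phi]$ are multiples of $\bar\sigma$. They use neither (2.1) nor the assumption on $n$. We evaluate on two embedded surfaces, for which $\delta=0$.

*The diagonal in the square of a K3 surface.* Use the same metric on both factors, with Kähler class of square $1$. Both classes are multiples of $\bar\sigma$ by symmetry. Here
$$h^4=6,\qquad c_2h^2=48,\qquad d=4,\qquad e=k=24.$$
Then (3.1) gives $\rho=0$, and Steps 3 and 4 give $8=24C_1$. So $C_1=\frac13$.

*An abelian surface in a variety of lines.* Take the hyperkähler fourfold of lines [BD] on a smooth cubic $g(x_0,x_1,x_2)+g'(x_3,x_4,x_5)=0$, with its Plücker class $h$. Multiplying $x_3,x_4,x_5$ by a primitive cube root of unity preserves $h$. It also preserves $\sigma$, on which it acts by its determinant. So it is a triholomorphic isometry.

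Its fixed locus $Z$ is the product of the plane cubics $g=0$ and $g'=0$. On $Z$ the tautological bundle $\mathcal S$ is $\mathcal O(-1,0)\oplus\mathcal O(0,-1)$. The standard formulas $h^4=108$, $c_2h^2=180$ and $c_2=5h^2-8c_2(\mathcal S)$ give
$$d=18,\qquad e=0,\qquad k=90-72=18.$$
Then (3.1) gives $\rho=36$, and Steps 3 and 4 give $9=6+36C_2$. So $C_2=\frac1{12}$. ∎

With the normalization (2.1), the identities become
$$5d=e+3k+\rho,\qquad \frac{75d^2}n=5d+k-e+12\delta. \tag{3.8}$$
In particular,
$$k\le\frac53d\ \text{ always},\qquad k\le d-\frac e5\ \text{ if $N$ is split}. \tag{3.9}$$

As an independent check, the 81 K3 surfaces in a generalized Kummer fourfold [HT] satisfy (3.8) with $(n,d,e,k,\rho,\delta)=(243,\frac{36}5,24,4,0,0)$.

Set $t_*=1.15$ if $n\le247$, and $t_*=1.18$ if $n\ge248$.

**Corollary 3.2.** *If $Z$ is a K3 surface, then $d>32t^2/(1+t)^2$ for $1\le t\le t_*$. In particular $d>8$.*

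*Proof.* The bound increases with $t$. It is less than $9.16$ at $t=1.15$, and less than $9.6$ at $t=1.18$.

Suppose $k<4$. Then $\chi(N)=4-k>0$, so $N\cong N^*$ has a nonzero section by Serre duality. This section is parallel by Bochner's principle. So $N$ is flat and $k=0$. If $\delta=0$, the second equation of (3.8) has no real solution, because $n<288$. Hence $\delta\ge2$, which gives $d\ge n/15>16$.

Suppose $k\ge4$. By (3.8), we have $d\ge7.2$ and $q(d)\ge0$, where $q(x)=75x^2/n-5x+20$. The function $q$ is convex, and
$$q(7.2)=\frac{3888}n-16,\qquad q(9.16)=\frac{6292.92}n-25.8,\qquad q(9.6)=\frac{6912}n-28.$$
The first two values are negative for $n\ge244$, and the third is negative for $n\ge248$. So $d>9.16$ always, and $d>9.6$ when $n\ge248$. ∎

## 4. Subvarieties of $\mathbb P(T_X)$

**Lemma 4.1.** *No proper subvariety of $E$ surjects onto $X$. If $W\in\{T,N\}$ is not split, no proper subvariety of $\mathbb P(W)$ surjects onto $Z$.*

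*Proof.* Let $W$ be the bundle in question, with $W=T_X$ in the first case. Each $S^jW^*$ is Hermite–Einstein with irreducible holonomy, so it is stable of degree zero. For large $j$, the degree $j$ equations of such a subvariety would form a subsheaf of $S^jW^*$ of positive, non-maximal rank. This subsheaf has degree zero by (P), contradicting stability. ∎

**Lemma 4.2.** *Let $W\in\{T,N\}$ and $t>0$.*

1. *If $W$ is not split and $c_2(W)t^2\le3d$, then $\ell_t$ is nef on $\mathbb P(W)$.*
2. *If $W$ is split, then $\ell_t$ is pseudoeffective on $\mathbb P(W)$. It is nef if $c_2(W)t^2\le d$.*

*Proof.* (1) The only proper irreducible subvarieties of $\mathbb P(W)$ are points and fibres. The class $\ell_s$ is Kähler for small $s>0$, and $\ell_s^3=3sd-c_2(W)s^3>0$ for $0<s<t$. Apply (A).

(2) We may pass to a cover on which $W=L\oplus L^{-1}$. Then $2\zeta=[\mathbb P(L)]+[\mathbb P(L^{-1})]$, which gives the first assertion.

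By (P), $(h\pm s\,c_1(L))^2=d-c_2(W)s^2$. Since there are no curves, (A) shows that $h\pm s\,c_1(L)$ is Kähler for $0<s<t$. Choose metrics on $L$ and $L^{-1}$ realizing this positivity. Their direct sum gives a Kähler form in $\ell_s$. ∎

**Proposition 4.3.** *The class $\ell_1$ is nef on $E$. Let $1\le t\le t_*$, and let $V\subsetneq E$ be an irreducible subvariety on which $\ell_t$ is not pseudoeffective. Then $t>1$, and one of the following holds:*

- *$\dim V=2$;*
- *$V$ is the image of $\mathbb P(T_Z)$, where $Z$ is a K3 surface with $d<8t^2$.*

*Proof.* Consider any surface $Z$ as above. By Lemma 4.2, $\ell_t$ is nef on $\mathbb P(T)$ unless $Z$ is a K3 surface with $d<8t^2$. By Corollary 3.2, this exception does not occur for $t=1$.

If $N$ is not split, $\ell_t$ is nef on $\mathbb P(N)$, since $kt^2\le\frac53dt^2<3d$. If $N$ is split, then $\ell_t$ is pseudoeffective on $\mathbb P(N)$, and $\ell_1$ is nef there by (3.9). If in addition $Z$ is a K3 surface with $d<8t^2$, then
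$$kt^2-d\le(t^2-1)d-\tfrac{24}5t^2\le t^2\big(8(t^2-1)-\tfrac{24}5\big)<0,$$
so $\ell_t$ is nef on $\mathbb P(N)$.

In all cases, then, $\ell_t$ is pseudoeffective on $\mathbb P(N)$ and nef on at least one of $\mathbb P(T)$ and $\mathbb P(N)$. The class $\ell_1$ is nef on both.

Now let $V$ be as in the statement. It does not lie in a fibre of $\pi$, where $\ell_t$ is Kähler. By Lemma 4.1, $\pi(V)$ is a surface. Let $Z$ be its normalization. Then $V$ lifts birationally to a subvariety $V'\subset\mathbb P(T\oplus N)$ that surjects onto $Z$.

Write $\{W,W'\}=\{T,N\}$ with $\ell_t$ nef on $\mathbb P(W)$. The blow-up of $\mathbb P(T\oplus N)$ along $\mathbb P(W')$ maps to $\mathbb P(W)$. On this blow-up, $\ell_t$ is the pullback of $\ell_t|_{\mathbb P(W)}$ plus $t$ times the exceptional divisor. So $\ell_t$ is pseudoeffective on every subvariety not contained in $\mathbb P(W')$.

It follows that $V'\subset\mathbb P(W')$ and that $\ell_t$ is not nef on $\mathbb P(W')$. Hence $t>1$. Either $V'$ is a surface or $V'=\mathbb P(W')$, and in the latter case $W'=T$. This proves the assertion about $V$.

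Finally, suppose that $s=\sup\{t:\ell_t\text{ is Kähler}\}$ is less than $1$. The nef class $\ell_s$ is a strict convex combination of a Kähler class and $\ell_1$. So it is nef and big on every proper subvariety of $E$. Also $\ell_s^7=p(s)>0$ by (2.2). By (A), $\ell_s$ is Kähler, a contradiction. ∎

## 5. An inequality on modifications

**Proposition 5.1.** *Let $1<t\le t_*$ and $\ell=\ell_t$. Let $\mu:\widetilde E\to E$ be a modification with $\widetilde E$ smooth. Suppose $\mu^*\ell=P+G$, with $P$ Kähler and $G$ an effective $\mathbb R$-divisor. Then*
$$P^7-\ell^7\le\frac{(t-1)(t+6)}6\,\big(h\ell^6-hP^6\big). \tag{5.1}$$

*Proof.* Put $\eta=t-1$, and define classes $Q_q\in H^{2q}(E,\mathbb R)$ by
$$Q_0=1,\qquad Q_1=\ell+\eta h=t\ell_1,\qquad Q_2=\ell Q_1+\eta t\,h^2,\qquad Q_q=\ell Q_{q-1}\quad(q\ge3).$$

By a *positive $q$-cycle* we mean a class $\Theta=g_*(\omega_1\cdots\omega_{r-q})\in H_{2q}(E,\mathbb R)$. Here $g:M\to E$ is a non-surjective holomorphic map from a connected compact Kähler manifold of dimension $r\geq q$, and the $\omega_i$ are nef classes on $M$.

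**Claim.** *$Q_q\cdot\Theta\ge0$ for every positive $q$-cycle $\Theta$.*

We use induction on $q$. The cases $q=0,1$ hold because $\ell_1$ is nef. Let $q\ge2$ and $V=g(M)$. We may assume $\dim V\ge q$, since otherwise $\Theta=0$. By Proposition 4.3 there are three cases.

*Case 1: $\ell$ is pseudoeffective on $V$.* Then $g^*\ell$ is a limit of big classes on $M$. On a modification, each of these is a Kähler class plus an effective $\mathbb R$-divisor. So $\ell\cdot\Theta$ is a limit of nonnegative combinations of positive $(q-1)$-cycles. By induction, $\ell Q_{q-1}\cdot\Theta\ge0$. When $q=2$, the extra term $\eta t\,h^2\cdot\Theta$ is also nonnegative.

*Case 2: $V$ is a surface.* Then $q=2$, and $\Theta$ is a nonnegative multiple of $[V]$. Expanding gives $Q_2=t^2\ell_1^2-\eta t\,h\zeta$. Since $h\zeta\cdot V=0$ by (P), we get $Q_2\cdot V=t^2\ell_1^2\cdot V\ge0$.

*Case 3: $V$ is the image of $\mathbb P(T_Z)$, with $Z$ a K3 surface and $d<8t^2$.* Put $u=\sqrt{d/8}$ and $\eta'=t/u-1$. By Corollary 3.2 we have $u\geq2t/(1+t)$, so $0<\eta'\le\eta/2$.

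The class $A=(t/u)\ell_u=\ell+\eta'h$ is nef on $\mathbb P(T_Z)$, which is the normalization of $V$. Hence $g^*A$ is nef. We have
$$Q_2=A^2+(\eta-2\eta')Ah+\big(\eta t-\eta'(\eta-\eta')\big)h^2,$$
and all coefficients are nonnegative. This settles $q=2$.

If $q=3$, then $\Theta$ is a nonnegative multiple of $[V]$. On $V$ we have $\ell^3=3td-24t^3$, $h\ell^2=2td$ and $h^2\ell=td$. Therefore
$$Q_3\cdot V=t\big(d(1+t+t^2)-24t^2\big).$$
This is nonnegative by Corollary 3.2 and the inequality $4(1+t+t^2)\ge3(1+t)^2$. The claim is proved.

Put $\Delta_j=\ell^j-P^j=G\sum_{i=0}^{j-1}\ell^iP^{j-1-i}$. Resolving the components of $G$ shows that $\mu_*(P^{6-q}G)$ is a nonnegative combination of positive $q$-cycles. The claim gives
$$\Delta_7+\eta\,h\Delta_6+\eta t\,h^2\Delta_5=\sum_{q=0}^6Q_q\,P^{6-q}G\ge0. \tag{5.2}$$

Write $P=h+D$, with $D=t\zeta-G$, and put $\epsilon_j=(t\zeta)^j-D^j$. Expand $h\Delta_6$ and $h^2\Delta_5$ in powers of $h$. Odd powers contribute zero by (P), so
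$$h\Delta_6=6h^2\epsilon_5+20h^4\epsilon_3,\qquad h^2\Delta_5=h^2\epsilon_5+10h^4\epsilon_3.$$
The class $\epsilon_3$ is divisible by $G$. No component of $G$ surjects onto $X$, by Lemma 4.1. Hence $h^4\epsilon_3=0$, and $h\Delta_6=6h^2\Delta_5$. Substituting this in (5.2) gives (5.1). ∎

## 6. The volume function

Let $w(t)=\operatorname{vol}(\ell_t)$ and $\tau=\sup\{t:\ell_t\text{ is big}\}$. Since $\ell_1$ is nef and $p(1)>0$, we have $w=p$ on $[0,1]$ and $\tau>1$.

Define
$$\Psi(t)=p(t)+\frac{(t-1)(t+6)}6\,h\ell_t^6=\frac t{42}\Big(7(t+5)p(t)-(t-1)(t+6)p'(t)\Big).$$
By (2.2) and (2.3),
$$\Psi(t)=\tfrac45t^3S(t)\big(n-\nu(t)\big), \tag{6.1}$$
where
$$S(t)=9t^4-5t^3-13t^2+10t+9,\qquad\nu(t)=\frac{1620\,t^4}{S(t)}.$$

On $[1,1.2]$ the polynomial $S$ is positive, since $S(1)=10$, $S'(1)=5$ and $S''>0$. The function $\nu$ is strictly increasing there. Indeed, with $x=1/t$, the derivative of $S/t^4$ with respect to $x$ is $36x^3+30x^2-26x-5$, which is positive for $x\geq5/6$. We need four values:

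| $t$ | $8/7$ | $1.15$ | $7/6$ | $1.18$ |
|---|---|---|---|---|
| $\nu(t)$ | $147456/605=243.72\ldots$ | $247.58\ldots$ | $256.38\ldots$ | $263.21\ldots$ |

So there is a unique $t_n\in(8/7,t_*)$ with $\nu(t_n)=n$.

**Proposition 6.1.** *We have $\tau\le t_n$, and*
$$8\int_0^\tau w\,dt\le8\int_0^\tau p\,dt-p(\tau)\frac{(\tau-1)(\tau+7)}{\tau+6}.$$

*Proof.* Suppose $\ell_{t_n}$ is big. Apply (5.1) to a decomposition as in (B). Since $hP^6\ge0$, we get $0<P^7\le\Psi(t_n)=0$, which is absurd. So $\tau\le t_n$, and $w(\tau)=0$.

The function $w^{1/7}$ is concave on $(0,\tau)$, so $w$ is locally Lipschitz there. Let $t\in(1,\tau)$ be a point where $w$ is differentiable. Choose decompositions $\mu_j^*\ell_t=P_j+G_j$ with $P_j^7\to w(t)$. For small $\varepsilon>0$, (C) gives
$$(1-\varepsilon)^7\,w\Big(\frac t{1-\varepsilon}\Big)=\operatorname{vol}(\ell_t-\varepsilon h)\ge\operatorname{vol}(P_j-\varepsilon h)\ge P_j^7-7\varepsilon\,hP_j^6.$$
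Letting $j\to\infty$ and then $\varepsilon\to0$, we obtain
$$\liminf_j hP_j^6\ge w(t)-\frac t7w'(t).$$

Put $c=w-p$. Then (5.1) and (2.3) give
$$c\le\frac{(t-1)(t+6)}6\Big(\frac t7c'-c\Big),$$
that is,
$$7(t+5)\,c\le(t-1)(t+6)\,c'.$$
The function $\varphi(t)=(t-1)^6(t+6)$ satisfies this relation with equality. Hence $c/\varphi$ is nondecreasing on $(1,\tau]$. Since $c(\tau)=-p(\tau)$,
$$c(t)\le-p(\tau)\,\frac{\varphi(t)}{\varphi(\tau)}\qquad(1\le t\le\tau).$$
Now integrate, using $8\int_1^\tau\varphi\,dt=(\tau-1)^7(\tau+7)$. ∎

**Proposition 6.2.** *We have*
$$8\int_0^\tau w\,dt\ge70\Big(\frac{h^4}{16}\Big)^2=\frac{63n^2}{1000}.$$

*Proof.* By local Torelli and the openness of the Kähler condition, there are projective deformations $X_j\to X$ with rational ample classes $h_j\to h$. Let $w_j(t)$ be the volume of $h_j+t\zeta$ on $E_j=\mathbb P(T_{X_j})$.

Let $Y$ be the blow-up of $X_j\times X_j$ along the diagonal. Its exceptional divisor is $E_j$. Let $\alpha=\frac12(\mathrm{pr}_1^*h_j+\mathrm{pr}_2^*h_j)$. Then
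$$\alpha^8=70(h_j^4/16)^2,\qquad(\alpha-tE_j)|_{E_j}=h_j+t\zeta,$$
and $\alpha-\varepsilon E_j$ is ample for small $\varepsilon>0$. Filtering sections by their order of vanishing along $E_j$ gives (see [LM, Corollary 4.25] or [BFJ])
$$(\alpha-\varepsilon E_j)^8=8\int_\varepsilon^\infty\operatorname{vol}_{Y|E_j}(\alpha-tE_j)\,dt\le8\int_0^\infty w_j\,dt.$$
Here $\operatorname{vol}_{Y|E_j}$ is the restricted volume, which is at most the volume of the restriction. Letting $\varepsilon\to0$ gives $70(h_j^4/16)^2\le8\int_0^\infty w_j\,dt$.

By (B), $\limsup w_j\le w$ pointwise. Fix $s\in(0,1)$ with $\ell_s$ Kähler. Then $w_j(s)\to w(s)>0$, while $w_j(\tau+1)\to0$. Since $w_j^{1/7}$ is concave on its support, that support lies in $[0,\tau+2]$ for large $j$.

The $w_j$ are also uniformly bounded. Indeed, for a fixed large $K$, the class $Kh_j+t\zeta$ is ample for $0<t\le\tau+2$ and large $j$, and its volume bounds $w_j(t)$. The reverse Fatou lemma finishes the proof. ∎

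## 7. Proof of Theorem 1

Regard $n$ as a real parameter in (2.2), and put
$$F(n,t)=\frac{63n^2}{1000}-8\int_0^tp(s)\,ds+p(t)\,\frac{(t-1)(t+7)}{t+6}.$$
Propositions 6.1 and 6.2 give $F(n,\tau)\le0$. Differentiating, we find
$$\frac{\partial F}{\partial t}=-\frac{42(t+7)}{t(t+6)^2}\,\Psi(t). \tag{7.1}$$
By (6.1), $F(n,\cdot)$ decreases on $[1,t_n]$. Since $\tau\le t_n$, the function $H(t)=F(\nu(t),t)$ satisfies
$$H(t_n)=F(n,t_n)\le0. \tag{7.2}$$

We show that in fact $H>0$ on $[8/7,\,1.18]$. We have $\partial F/\partial n=0.126\,n-b(t)$, where
$$b(t)=\frac{168}5t^4-\frac{112}5t^6+8t^8-\frac{(t-1)(t+7)}{t+6}\Big(\frac{84}5(t^3-t^5)+8t^7\Big).$$
Since $\partial F/\partial t$ vanishes along $n=\nu(t)$,
$$H'(t)=\nu'(t)\big(0.126\,\nu(t)-b(t)\big).$$
Differentiating (7.1) with respect to $n$, and using $S>0$, shows that $b$ is increasing. Therefore:

- on $[8/7,\,7/6]$, we have $b\le b(7/6)=30.58\ldots$ and $0.126\,\nu>30.7$;
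- on $[7/6,\,1.18]$, we have $b\le b(1.18)=31.73\ldots$ and $0.126\,\nu>32.3$.

So $H$ is increasing on $[8/7,\,1.18]$.

At $t=8/7$, the exact values are
$$y:=\frac{\nu(t)}{t^4}=\frac{86436}{605},\qquad\frac{b(t)}{t^4}=\frac{2349}{140},\qquad\frac{(t-1)(t+7)}{t(t+6)}=\frac{57}{400}.$$
Hence
$$\begin{aligned}
\frac{H(8/7)}{(8/7)^8}&=\frac{63}{1000}y^2-\frac{2349}{140}y+1296\cdot\frac{343}{400}\\
&=1285.935\ldots-2397.144\ldots+1111.32\;>\;0.1.
\end{aligned}$$

Thus $H(t_n)>0$, contradicting (7.2). Therefore $n\le243$, which means $\chi(X)\ge108$. ∎
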